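\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{F}_2}
\newcommand{\HW}{\mathrm{HW}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{On the ADE classification of nodal leaves\\ of real integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We determine which immersed Lagrangian surfaces with transverse double
  points occur as compact leaves of subanalytic integrable systems with two
  degrees of freedom. No non-degeneracy is assumed. The answer consists of
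  the torus, the Klein bottle, the configurations of spheres along a Dynkin
  or extended Dynkin diagram, and three families of quotients of these. With
  any larger number of degrees of freedom, the dual graph of such a leaf is
  still a Dynkin or extended Dynkin diagram.
\end{abstract}

\noindent\textbf{Keywords:} integrable systems, singular Lagrangian
fibrations, Dynkin diagrams, wrapped Floer homology, subanalytic geometry.

\noindent\textbf{Math. Class.:} 37J35, 37J30, 53D12, 53D40, 32B20, 16G20.

\section{Introduction}

An integrable system $F=(f_1,\dots,f_n)$ on a symplectic manifold of
dimension $2n$ divides it into leaves, the connected components of the fibres
of $F$. The compact regular leaves are tori. A semi-global theory of the
other leaves has two tasks: to say which leaves occur, and to describe the
system near each of them. Two classical settings are well understood.
\begin{itemize}
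\item If the critical points are non-degenerate, there are local normal forms
  \cite{eliasson} and, under a further stability condition, a topological
  description of the leaves \cite{zung}. For $n=2$, a compact leaf which is a
  surface with transverse double points is then a pinched torus, that is, a
  cycle of spheres meeting at focus-focus points. V\~u Ng\d oc \cite{san}
  found the symplectic invariants of its neighbourhood; see
  \cite{pelayo-tang} for several pinches.
\item If $n=2$ and $f_1+if_2$ is holomorphic on a holomorphic symplectic
  surface, the leaves are the fibres listed by Kodaira \cite{kodaira}. The
  cycles of spheres are the diagrams $\tilde A_k$. They are joined by
  $\tilde D_k$, $\tilde E_6$, $\tilde E_7$ and $\tilde E_8$, which are
  degenerate as real systems.
\end{itemize}
Beyond these settings, the results we know of concern particular singularity
types, as in \cite{bgk}. Kodaira's argument does not extend. It uses the fact
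that a nearby fibre is homologous to a positive combination of the components
of the singular one. In a real system the nearby tori may be folded and
null-homologous, and other singular leaves may accumulate on the given one.
Both things happen for the geodesic flow of an ellipsoid near the zero section.

We show here that the Dynkin diagrams nevertheless govern the real case. The
only hypothesis on the system is a tameness condition, which every
real-analytic system satisfies. The differential of $F$ may well vanish on the
whole leaf.

The proof counts trajectories joining two small discs transverse to the leaf.
Integrability allows $O(T^n)$ of them in time $T$. Floer theory forces at
least as many as the growth of an algebra attached to the dual graph, and this
growth is exponential unless the graph is Dynkin or extended Dynkin.

Several ingredients come from earlier work. Obstructions to analytic
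integrability go back to Kozlov \cite{kozlov} and Taimanov \cite{taimanov},
for natural systems and geodesic flows. Our statements on fundamental groups
extend Taimanov's theorem to systems with no distinguished Hamiltonian.
Integration of subanalytic functions and o-minimal counting, which give our
upper bound, are also used by Chen and Jiang \cite{chen-jiang} in their work
on the analytic entropy conjecture. The comparison with radial Hamiltonians
follows \cite{frauenfelder-schlenk,macarini-schlenk}, and the use of the
product in wrapped Floer homology follows Alves and Meiwes
\cite{alves-meiwes}. Polynomial bounds on Floer-theoretic growth were obtained
by McLean \cite{mclean} for affine varieties and by Barut and Ginzburg
\cite{barut-ginzburg} for toric systems. The algebra we need was computed by
Etg\"u and Lekili \cite{etgu-lekili} for $n=2$ and by Karabas and Lee
\cite{karabas-lee} in general.

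\section{Statement of the result}

Throughout, $(M,\omega)$ is a real-analytic symplectic manifold of dimension
$2n\geq4$. The Hamiltonian vector field of $f$ is written $X_f$.

\begin{defi}
  A \textbf{momentum map} is a $C^2$ map $F=(f_1,\dots,f_n):M\to\R^n$ such
  that $\{f_i,f_j\}=0$ and $dF$ has rank $n$ on a dense set. Its
  \textbf{leaves} are the connected components of its fibres. A union of
  leaves is called \textbf{saturated}.
\end{defi}

The joint flow $\Phi_t$, $t\in\R^n$, of the fields $X_{f_i}$ is defined for
all $t$ on any compact saturated set.

\begin{defi}
  A momentum map is \textbf{tame} if it is subanalytic and if, for every
  compact saturated subanalytic set $N$, the map $(t,z)\mapsto\Phi_t(z)$ is
  subanalytic on $\R^n\times N$.
\end{defi}

Every real-analytic momentum map is tame, since its joint flow is analytic.

\begin{defi}
  A compact leaf $\Lambda$ is \textbf{nodal} if it is the image of a
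  Lagrangian immersion of a closed manifold whose only multiple points are
  transverse double points, called nodes. The connected components of this
  manifold are the \textbf{components} of $\Lambda$. The \textbf{dual graph}
  has a vertex for each component and an edge for each node; loops and
  multiple edges are allowed.
\end{defi}

This is a condition on the set $\Lambda$ alone. By an \textbf{ADE graph} we
mean one of the Dynkin diagrams $A_k$ ($k\geq1$), $D_k$ ($k\geq4$), $E_6$,
$E_7$, $E_8$, or one of the extended diagrams $\tilde A_k$ ($k\geq0$),
$\tilde D_k$ ($k\geq4$), $\tilde E_6$, $\tilde E_7$, $\tilde E_8$. Here
$\tilde A_k$ is the cycle with $k+1$ vertices, so that $\tilde A_0$ is the
graph of the simple focus-focus leaf.

\begin{theo}\label{theo:main}
  Let $n=2$. Up to homeomorphism, the nodal leaves of tame momentum maps are
  exactly the following:
  \begin{enumerate}
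  \item the torus and the Klein bottle;
  \item the configurations of spheres whose dual graph is an ADE graph;
  \item the quotients of the configurations $A_{2k-1}$, $\tilde A_{2k-1}$
    $(k\geq1)$ and $\tilde D_{2k}$ $(k\geq2)$ by a free involution which
    preserves some component.
  \end{enumerate}
\end{theo}

The three families of quotients are chains of spheres in which one end is
replaced by $\R P^2$, chains in which both ends are, and forked chains in
which the end opposite to the fork is. For $\tilde D_4$, the last description
means a projective plane meeting two disjoint spheres.

\begin{theo}\label{theo:graph}
  Let $n\geq2$ and let $\Lambda$ be a nodal leaf of a tame momentum map. Then
  its dual graph is an ADE graph. If $\Lambda$ has no node, then
  $\pi_1(\Lambda)$ has an abelian subgroup of finite index.
\end{theo}

The proof also gives phase spaces on which no Hamiltonian at all is
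analytically integrable with compact leaves.

\begin{theo}\label{theo:cotangent}
  Let $Q$ be a closed connected analytic manifold whose fundamental group has
  no abelian subgroup of finite index. Then no open neighbourhood of the zero
  section of $T^*Q$ carries a tame momentum map whose leaves are all compact.
\end{theo}

Section~\ref{sec:count} contains the upper bound on the number of
trajectories and Section~\ref{sec:floer} the lower bound. The restrictions
are deduced in Section~\ref{sec:necessity}, and the leaves of
Theorem~\ref{theo:main} are constructed in Section~\ref{sec:realisation}.

\section{The number of trajectories}\label{sec:count}

Let $F$ be tame. We embed $M$ analytically in a Euclidean space, and say
\emph{definable} for globally subanalytic. A relatively compact subanalytic
subset of $M$ is definable. We use the following facts.
\begin{itemize}
\item[(S1)] Compact definable sets have definable triangulations. A continuous
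  definable map is definably trivial over each piece of some finite definable
  partition of its image (Hardt). See \cite[Chapters 8 and 9]{vdd}.
\item[(S2)] If $g(x,s)$ is definable and is integrable over $s\in[0,1]$ for
  each $x$, then $\int_0^1g(x,s)\,ds$ is a finite sum of products of definable
  functions of $x$ and of logarithms of such functions
  \cite{clr,cluckers-miller}. It is therefore definable in the larger
  structure $\R_{\mathrm{an},\exp}$.
\item[(S3)] The structure $\R_{\mathrm{an},\exp}$ is o-minimal \cite{dmm}.
  Hence the number of connected components is bounded in any family of sets
  definable in it.
\end{itemize}

\begin{defi}
  A \textbf{cut-off} is a $C^2$ function $H:M\to[0,1]$, together with a
  compact saturated definable set $N$, such that $H=1$ outside $N$ and
  $X_H=\sum v_iX_{f_i}$ on $N$, where $v:N\to\R^n$ is continuous, definable
  and constant on each leaf.
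\end{defi}

On $N$, the flow of $H$ is $\varphi^T(z)=\Phi_{Tv(z)}(z)$.

\begin{lemm}\label{lemm:cutoff}
  Let $K\subset M$ be compact. Assume that the leaves meeting $K$ are compact
  and lie in an open set $U$. Then there is a cut-off with $N\subset U$ and
  $H=0$ near $K$.
\end{lemm}
\begin{proof}
  Let $\Lambda\subset F^{-1}(c)$ be one of these leaves. The fibre is
  subanalytic, hence locally connected. So $\Lambda$ has a definable open
  neighbourhood $V$, with compact closure in $U$, such that
  $\overline V\cap F^{-1}(c)=\Lambda$. Choose $\delta>0$ with $|F-c|>\delta$
  on $\partial V$. Then
  \begin{equation}\label{equ:N}
    N_\Lambda=V\cap\{|F-c|\leq\delta\}
  \end{equation}
  is compact and saturated. Let $\chi:\R\to[0,1]$ be $C^2$ and piecewise
  polynomial, equal to $0$ below $1/3$ and to $1$ above $2/3$. Put
  $H_\Lambda=\chi(|F-c|^2/\delta^2)$ on $N_\Lambda$ and $H_\Lambda=1$
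  elsewhere. The product of finitely many of these functions vanishes near
  $K$. We take it for $H$, and the union of the corresponding sets
  $N_\Lambda$ for $N$.
\end{proof}

\begin{lemm}\label{lemm:paths}
  Consider a definable family of continuous paths in a compact definable set
  $Y$.
  \begin{enumerate}
  \item If the paths are loops based at $y_0$, they represent finitely many
    elements of $\pi_1(Y,y_0)$.
  \item If $Y$ is mapped continuously to a connected Riemannian manifold $W$,
    the lifts of the paths to the universal cover of $W$ have bounded
    diameter.
  \end{enumerate}
\end{lemm}
\begin{proof}
  Triangulate $Y$. By (S3), the preimage under a path of the open star of a
  vertex has a bounded number of components. Each path can thus be cut into a
  bounded number of arcs, each lying in an open star. A loop of this kind is
  homotopic to an edge loop of bounded length, which gives the first point.
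  The second holds because closed stars are compact and simply connected.
\end{proof}

Fix a cut-off. The critical set $\Sigma$ of $F$ in $N$ is definable and
nowhere dense in $M$, and $F(\Sigma)$ has dimension less than $n$. Hence
\[
  N^\circ=N\setminus F^{-1}(F(\Sigma))
\]
has full measure in $N$. Each leaf in $N^\circ$ is a single orbit of $\Phi$,
and is a torus.

Let also $O\subset M$ be a definable open set and $\pi:O\to\R^n$ a definable
map. For $T\geq1$ and $a,b\in\R^n$ we put
\[
  Z(T,a,b)=\{z\in N^\circ:\ z\in\pi^{-1}(a),\ \varphi^T(z)\in\pi^{-1}(b)\}.
\]

\begin{prop}\label{prop:count}
  There is a constant $C$, independent of $T$, $a$ and $b$, such that
  $Z(T,a,b)$ has at most $CT^n$ elements whenever it is finite.
\end{prop}
\begin{proof}
  1. Apply (S1) to $F|_{N^\circ}$ and separate the components of the fibres.
  This writes $N^\circ$ as a finite union of sets $e(B\times Y)$, where
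  $B\subset\R^n$ is definable, $Y$ is a definable torus, and $e$ is a definable
  embedding which maps $\{c\}\times Y$ onto a leaf in $F^{-1}(c)$. It is
  enough to count the points in one such piece.

  Choose $y_0\in Y$ and definable loops $\ell_1,\dots,\ell_n$ forming a basis
  of $\pi_1(Y,y_0)$. Using a triangulation, choose also a definable family of
  paths $\gamma_y$ from $y_0$ to $y$, for $y\in Y$. It need not be continuous
  in $y$.

  On each leaf, let $\kappa$ be the closed $\R^n$-valued $1$-form dual to the
  frame $(X_{f_1},\dots,X_{f_n})$. Its integral along a trajectory of $\Phi$
  is the elapsed joint time. Put
  \[
    \tau_i(c)=\int_{e(c,\ell_i)}\kappa,\qquad
    \sigma(c,y)=\int_{e(c,\gamma_y)}\kappa .
  \]
  A continuous definable path is rectifiable and is $C^1$ off a finite set,
  and $\kappa$ is bounded on each leaf. So these integrals converge. Their
  integrands are definable, and by (S2) the functions $\tau_i$ and $\sigma$
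  are definable in $\R_{\mathrm{an},\exp}$. The vectors $\tau_i(c)$ are a
  basis of the period lattice.

  2. Let $z=e(c,y)$ and $\Phi_t(z)=e(c,y')$. Follow $\gamma_y$, then the
  trajectory $(\Phi_{st}(z))_{0\leq s\leq1}$ read in $Y$, then $\gamma_{y'}$
  backwards. The class $m=m(z,t)\in\Z^n$ of this loop is characterised by
  \begin{equation}\label{equ:time}
    t=\sigma(c,y')-\sigma(c,y)+\sum_i m_i\tau_i(c).
  \end{equation}
  In particular $m(z,t+t')=m(z,t)+m(\Phi_t(z),t')$. Since the joint flow is
  subanalytic, the loops obtained for $|t|\leq\max|v|$ form a definable
  family. By Lemma~\ref{lemm:paths}, $m$ is bounded for these $t$, uniformly
  in $z$. Cutting $[0,T]$ into at most $2T$ intervals of length at most $1$
  gives
  \begin{equation}\label{equ:winding}
    |m(z,Tv(z))|\leq C_1T .
  \end{equation}

  3. For $m\in\R^n$, let $Z_m(T,a,b)$ be the set of points
  $z=e(c,y)\in\pi^{-1}(a)$ for which there is $y'\in Y$ such that
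  $e(c,y')\in\pi^{-1}(b)$ and \eqref{equ:time} holds with $t=Tv(z)$. These
  sets form a family, with real parameters $(m,T,a,b)$, which is definable in
  $\R_{\mathrm{an},\exp}$. By (S3), those which are finite have at most $C_2$
  elements. For $m\in\Z^n$ they are contained in $Z(T,a,b)$. By
  \eqref{equ:winding}, the part of $Z(T,a,b)$ in our piece is covered by the
  $O(T^n)$ of them with $m\in\Z^n$ and $|m|\leq C_1T$.
\end{proof}

\section{The growth of Floer homology}\label{sec:floer}

Let $(W,\lambda)$ be the completion of a Liouville domain and $K$ its
skeleton. The radial coordinate $r:W\to[0,\infty)$ is proper, vanishes exactly
on $K$ and is smooth elsewhere. Let $L,L'$ be exact Lagrangian submanifolds,
conical at infinity, and let $g_L,g_{L'}$ be primitives of $\lambda$ on them.
We recall what we need about wrapped Floer homology, with coefficients in $\K$
\cite{abouzaid-seidel,alves-meiwes}.

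Let $G$ be a Hamiltonian equal to $sr+\mathrm{const}$ at infinity, where the
slope $s>0$ is not the length of a Reeb chord from $L$ to $L'$. A
\emph{chord} of $G$ is a trajectory $x:[0,1]\to W$ from $L$ to $L'$. Its
action is
\[
  \int x^*\lambda-\int_0^1G(x(t))\,dt+g_L(x(0))-g_{L'}(x(1)).
\]
When the chords are non-degenerate they generate a complex, with homology
$\HF(G)$. Neither the differential nor the continuation maps for $G\leq G'$
increase the action. Continuation maps therefore act on the homology
$\HF^{>c}(G)$ of the quotient complex generated by the chords of action
greater than $c$. The direct limit of the groups $\HF(G)$ is $\HW(L,L')$. We
write $\HW_s(L,L')$ for the subspace coming from slopes less than $s$. Its
dimension does not change under compactly supported Hamiltonian isotopies of
$L$ or $L'$. Finally $\HW(L,L)$ is an algebra, and
\begin{equation}\label{equ:product}
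  \HW_s(L,L)\cdot\HW_{s'}(L,L)\subset\HW_{s+s'}(L,L).
\end{equation}

In this section we make two assumptions.
\begin{itemize}
\item[(H1)] An open neighbourhood $M$ of $K$ has an analytic structure for
  which $\omega=d\lambda$ is analytic. It carries a tame momentum map and a
  cut-off $(H,N)$ with $H=0$ near $K$. We extend $H$ by $1$ to $W$.
\item[(H2)] There are a definable open set $O\subset M$, a definable analytic
  submersion $\pi:O\to\R^n$, and a smooth family $L_a$ of compactly supported
  Hamiltonian deformations of $L=L_0$, for small $a\in\R^n$, such that $L_a$
  coincides with $\pi^{-1}(a)$ in a fixed neighbourhood of $N$.
\end{itemize}

\begin{prop}\label{prop:growth}
  One has $\dim\HW_s(L,L)=O(s^n)$ as $s\to\infty$.
\end{prop}
\begin{proof}
  Rescale $r$ so that $N\subset\{r<1\}$, and choose $0<\varepsilon<1$ with
  $H=0$ on $\{r\leq\varepsilon\}$. Let $\beta$ bound $|g_{L_a}|+|g_{L_b}|$ for
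  all small $a,b$. We may assume that $s$ is not the length of a Reeb chord.
  Put $T=2s+2\beta+2$.

  The map $z\mapsto(\pi(z),\pi(\varphi^T(z)))$ is a $C^1$ map between manifolds
  of dimension $2n$. By Sard's theorem it has a small regular value $(a,b)$
  outside the image of the null set $N\setminus N^\circ$. The chords of $TH$
  from $L_a$ to $L_b$ which lie in $N$ are then non-degenerate, hence finite
  in number, and their initial points form the set $Z(T,a,b)$.

  Let $k$ be a convex function, zero on $[0,1]$ and of slope $s$ on
  $[2,\infty)$, so that $0\leq rk'(r)-k(r)\leq2s$. Consider
  \[
    G_-=k(r)\ \leq\ G=TH+k(r)\ \leq\ G_+=k_+(r),
  \]
  where $k_+$ is convex, zero on $[0,\varepsilon/2]$, linear at infinity, and
  steep enough for the last inequality to hold. We use the pair $(L_a,L_b)$.

  A chord of $G_-$ has action at least $rk'-k-\beta\geq-\beta$, and the same
  bound holds for $G_+$. A chord of $G$ either lies in $N$, where it is a chord
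  of $TH$, or avoids $N$. In the second case its action is at most
  $2s-T+\beta=-\beta-2$. With $c=-\beta-1$, the continuation map from $G_-$ to
  $G_+$ thus factors as
  \begin{equation}\label{equ:sandwich}
    \HF(G_-)=\HF^{>c}(G_-)\longrightarrow\HF^{>c}(G)
    \longrightarrow\HF^{>c}(G_+)=\HF(G_+).
  \end{equation}
  To define these groups we replace the three Hamiltonians by smooth
  non-degenerate ones which are $C^2$-close to them, adding small constants to
  keep their order. Their flows change little in the $C^1$ sense. The actions
  of the chords just estimated stay on the same side of $c$, and each
  non-degenerate chord in $N$ gives exactly one new chord. So the middle group
  has dimension at most $\#Z(T,a,b)$. By Proposition~\ref{prop:count},
  $\dim\HW_s(L,L)=\dim\HW_s(L_a,L_b)\leq CT^n$.
\end{proof}

\begin{prop}\label{prop:pi1}
  Assume moreover that $W=T^*Q$, with $Q$ closed and connected, and that $L$
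  is a compactly supported Hamiltonian deformation of a cotangent fibre. Then
  $\pi_1(Q)$ has an abelian subgroup of finite index.
\end{prop}
\begin{proof}
  Each $L_a$ is contractible. Join each point of $L_a\cap N$ to a base point
  of $L$ by a path of bounded length, running first in $L_a$ and then along the
  deformation. A path in $N$ from $L_a$ to $L_b$ then has a class in
  $\pi_1(Q)$. The Floer complexes and the maps \eqref{equ:sandwich} split
  according to homotopy classes. The group $\HW(L,L)$ is the homology of the
  based loop space of $Q$, compatibly with this splitting
  \cite{abbondandolo-schwarz}, so every summand is non-zero. By
  \eqref{equ:sandwich} with $s$ large, every element of $\pi_1(Q)$ is the class
  of a trajectory in $N^\circ$ from some $L_a$ to some $L_b$.

  In the notation of the proof of Proposition~\ref{prop:count}, this
  trajectory goes from $e(c,y)$ to $e(c,y')$. It is homotopic in its leaf to
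  the image under $e(c,\cdot)$ of
  \[
    (\gamma_y^{-1}\ell_1\gamma_y)^{m_1}\cdots
    (\gamma_y^{-1}\ell_n\gamma_y)^{m_n}\,(\gamma_y^{-1}\gamma_{y'}).
  \]
  Its class is thus $g_1^{m_1}\cdots g_n^{m_n}g$, where the $g_i$ commute. The
  images of the $n+1$ paths in parentheses belong to finitely many definable
  families of paths in $N$. By the second point of Lemma~\ref{lemm:paths},
  only finitely many tuples $(g_1,\dots,g_n,g)$ occur. So $\pi_1(Q)$ is a
  finite union of cosets of abelian subgroups. By Neumann's lemma
  \cite{neumann}, one of these subgroups has finite index.
\end{proof}

\section{Necessity}\label{sec:necessity}

\begin{proof}[Proof of Theorem~\ref{theo:cotangent}]
  Suppose such a momentum map exists. Lemma~\ref{lemm:cutoff}, applied to the
  zero section, gives (H1). For (H2), let $\pi$ be the projection to an
  analytic chart of $Q$, restricted to a relatively compact definable
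  neighbourhood of $N$ and to a smaller chart. Let $L_a$ be the image of the
  fibre over $0$ under the lifted translation by $a$, cut off far from $N$.
  Proposition~\ref{prop:pi1} gives a contradiction.
\end{proof}

Let now $\Lambda$ be a nodal leaf, with components $Q_v$ and dual graph
$\Gamma$. By Weinstein's neighbourhood theorem, a neighbourhood of $\Lambda$
is symplectomorphic to a neighbourhood of the skeleton in a plumbing $W$ of the
cotangent bundles $T^*Q_v$ along $\Gamma$. We shrink $M$ to this
neighbourhood, so that $K=\Lambda$. Let $L$ be the union of one cotangent fibre
$L_v$ for each component, over a point $p_v$ away from the nodes.

\begin{lemm}\label{lemm:hyp}
  After a compactly supported Hamiltonian deformation of $L$, the assumptions
  (H1) and (H2) hold.
\end{lemm}
\begin{proof}
  Take analytic Darboux coordinates $(x,\xi)$ at $p_v$ in which $\{x=0\}$ is
  tangent to $L_v$. Locally $L_v=\{x=dg(\xi)\}$ with $g=O(|\xi|^3)$. Multiply
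  $g$ by a function which vanishes near $0$ and equals $1$ outside a very small
  ball. This $C^1$-small Hamiltonian deformation makes $L_v$ equal to $\{x=0\}$
  near $p_v$, and $p_v$ is still its only point on $\Lambda$.

  In that smaller region, define $L_a$ by
  $x=d(\chi(\xi)\langle a,\xi\rangle)$, where $\chi$ has small support and
  equals $1$ for $|\xi|\leq\delta$. Let $O$ be the union over $v$ of the boxes
  $\{|x|<\delta,\ |\xi|<\delta\}$, with $\delta$ small, and let $\pi=x$. The
  closed set $L\setminus O$ misses $\Lambda$. So $\Lambda$ has a neighbourhood
  $U$ in which $L_a$ coincides with $\pi^{-1}(a)$ for all small $a$. Since
  $\Lambda$ is a leaf, Lemma~\ref{lemm:cutoff} gives a cut-off with
  $N\subset U$.
\end{proof}

Replace each edge of $\Gamma$ by two opposite arrows. Let $R$ be the path
algebra of this quiver over $\K$, with paths composed from left to right. Let
$1_v$ be the trivial path at $v$ and $J$ the ideal generated by the arrows. The
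numbers $c_{vw}$ of arrows from $v$ to $w$ form a symmetric matrix, to which a
loop of $\Gamma$ contributes $2$. We denote its largest eigenvalue by
$\rho(\Gamma)$.

A connected graph satisfies $\rho(\Gamma)\leq2$ if and only if it is an ADE
graph. For simple graphs this is Smith's theorem \cite{smith}. A loop or a
double edge already has $\rho=2$, and adding anything to it increases $\rho$.

The next lemma is a form of the Golod--Shafarevich inequality
\cite{golod-shafarevich,vinberg}.

\begin{lemm}\label{lemm:gs}
  Let $I\subset R$ be the ideal generated by one element $r_v\in1_vJ^21_v$ for
  each vertex $v$. If $\rho(\Gamma)>2$, then $\dim R/(I+J^k)$ grows
  exponentially with $k$.
\end{lemm}
\begin{proof}
  Put $P_k(v)=1_vR/1_v(I+J^k)$ and $d_k(v)=\dim P_k(v)$, so that $d_0(v)=0$ and
  $d_1(v)=1$. Let $\alpha$ range over the arrows leaving $v$, and let
  $t(\alpha)$ be the endpoint of $\alpha$. For $k\geq1$ we have
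  \[
    1_vJ=\bigoplus_\alpha\alpha R,\qquad
    1_v(I+J^{k+1})=r_vR+\bigoplus_\alpha\alpha\,(I+J^k).
  \]
  The quotient of these two spaces has dimension $d_{k+1}(v)-1$. Write
  $r_v=\sum\alpha\,r_{v,\alpha}$ with $r_{v,\alpha}\in J$. The quotient is then
  the cokernel of the well-defined map
  \[
    P_{k-1}(v)\longrightarrow\bigoplus_\alpha P_k(t(\alpha)),\qquad
    x\longmapsto(r_{v,\alpha}\,x)_\alpha .
  \]
  Hence $d_{k+1}(v)\geq\sum_wc_{vw}d_k(w)-d_{k-1}(v)$. Let $(\mu_v)$ be a
  positive eigenvector for $\rho=\rho(\Gamma)$, and put
  $u_k=\sum\mu_vd_k(v)$. This sequence is non-decreasing and $u_1>0$. We get
  $u_{k+1}\geq\rho u_k-u_{k-1}\geq(\rho-1)u_k$.
\end{proof}

We use the following description of the wrapped algebra, stated over $\K$.

\begin{theo}[Karabas and Lee {\cite[Theorem 1.1]{karabas-lee}}]
  \label{theo:kl}
  Assume that the $Q_v$ are oriented, and orient the edges of $\Gamma$. Then
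  $\HW(L,L)$ is the cohomology of a differential graded algebra $\mathcal P$
  which is freely generated, over the idempotents $1_v$, by:
  \begin{itemize}
  \item two opposite arrows $x_e,y_e$ for each edge $e$, which are cycles of
    degrees $0$ and $2-n$;
  \item at each vertex $v$, a semifree model $\mathcal C_v$ of the chains on
    the based loop space of $Q_v\setminus\{\mathrm{pt}\}$;
  \item at each vertex $v$, an element $h_v$ of degree $1-n$.
  \end{itemize}
  Let $\eta_v\in\mathcal C_v$ be the cycle of degree $2-n$ given by the sphere
  around the puncture. For $n\geq3$,
  \[
    dh_v=\eta_v+\sum_{e:v\to\bullet}x_ey_e+\sum_{e:\bullet\to v}y_ex_e .
  \]
  For $n=2$, one has $dh_v=\eta_v\Pi_v+\Pi'_v$ up to the order of the factors,
  where $\Pi_v$ and $\Pi'_v$ are products of elements $1_v+x_ey_e$ and
  $1_v+y_ex_e$; in this case $\mathcal P$ is moreover localised at the
  elements $1_v+x_ey_e$.
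\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:graph}]
  If there is no node, the graph is $A_1$, and the statement on $\pi_1$ follows
  from Lemma~\ref{lemm:hyp} and Proposition~\ref{prop:pi1}. We turn to the
  general case.

  1. Suppose first that the components are orientable. Mapping the loop space
  to a point gives an augmentation $\mathcal C_v\to\K$. It sends $\eta_v$ to
  $0$ if $n\geq3$ and to $1$ if $n=2$. In both cases it turns $dh_v$ into an
  element $r_v\in1_vJ^21_v$. Let $I$ be the ideal generated by these elements.
  For each $k$ we obtain a morphism of differential algebras
  \[
    \mathcal P\longrightarrow R/(I+J^k),
  \]
  with zero differential on the right. It is the augmentation on
  $\mathcal C_v$, it kills $h_v$, and it sends each arrow to itself. For $n=2$
  it extends to the localisation because $J$ is nilpotent in the target.

  The idempotents and the arrows define finitely many classes in $\HW(L,L)$,
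  which lie in some $\HW_{s_0}(L,L)$. By \eqref{equ:product}, products of at
  most $k$ of them lie in $\HW_{ks_0}(L,L)$. The images of these products span
  $R/(I+J^k)$. Lemma~\ref{lemm:hyp} and Proposition~\ref{prop:growth} now give
  \[
    \dim R/(I+J^k)\leq\dim\HW_{ks_0}(L,L)=O(k^n).
  \]
  By Lemma~\ref{lemm:gs}, $\rho(\Gamma)\leq2$.

  2. A connected finite cover $\Lambda'$ of $\Lambda$ extends to a cover of a
  neighbourhood, and is a nodal leaf of the lifted momentum map. This map is
  tame: the graph of its joint flow is a union of connected components of the
  preimage of the original graph. The pull-back to the dual graph $\Gamma'$ of
  the positive eigenvector $\mu$ satisfies
  $\sum_wc'_{vw}\mu_w\geq\rho(\Gamma)\mu_v$, so
  $\rho(\Gamma)\leq\rho(\Gamma')$.

  The group $\pi_1(\Lambda)$ is the free product of the $\pi_1(Q_v)$ and of a
  free group. If some component is not orientable, there is therefore a
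  connected double cover which restricts to the orientation cover of each
  component. Step 1 applies to this cover.
\end{proof}

\begin{proof}[Proof that the list of Theorem~\ref{theo:main} is complete]
  Let $n=2$. If there is no node, Theorem~\ref{theo:graph} leaves the sphere,
  the projective plane, the torus and the Klein bottle. All four are in the
  list.

  Otherwise every component carries a node. If some $\pi_1(Q_v)$ is infinite,
  it surjects onto $\Z/5$, and this surjection extends to $\pi_1(\Lambda)$. The
  dual graph of the corresponding cover has a vertex of valence at least $5$,
  which no ADE graph has. So the components are spheres and projective planes.
  If all are spheres, we are in the second case of the theorem.

  If not, take the double cover used above. It is a configuration of spheres
  along an ADE graph. The deck involution fixes the vertices lying over the
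  projective planes. It preserves no edge, since it acts freely on the nodes.

  If the graph is a cycle, the involution is the reflection through two
  opposite vertices, and the graph is $\tilde A_{2k-1}$. If it is a tree, the
  fixed set is connected, hence a single vertex, and the branches at this
  vertex are exchanged in pairs. The only such ADE trees are $A_{2k-1}$ and
  $\tilde D_{2k}$.
\end{proof}

\section{Realisation}\label{sec:realisation}

The torus is a regular leaf. The flat Klein bottle is the zero fibre of
$(\xi_1^2,\xi_2^2)$ on its cotangent bundle.

All other examples come from a complex surface $X$ with a holomorphic symplectic
form $\Omega$. We take $\omega=\re\Omega$, for which complex curves are
Lagrangian. An antiholomorphic involution $\theta$ with
$\theta^*\Omega=\overline\Omega$ preserves $\omega$. Its fixed set is empty or
is a totally real surface. Consequently, \emph{if $\theta$ has no fixed point
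outside a complex curve, it is free}.

\paragraph{Extended diagrams.}
Each of Kodaira's fibres $I_{k+1}$, $I^*_{k-4}$, $IV^*$, $III^*$, $II^*$ is the
central fibre of a relatively minimal elliptic surface $f:X\to\Delta$ over a
disc, with a section and with trivial canonical bundle \cite{kodaira}. The map
$(\re f,\im f)$ is an analytic momentum map. Its zero fibre is a configuration
of spheres of type $\tilde A_k$, $\tilde D_k$, $\tilde E_6$, $\tilde E_7$,
$\tilde E_8$ respectively.

\paragraph{Their quotients.}
We use the relatively minimal surface whose fibre over $t\neq0$ is
$\C^*/q(t)^{\Z}$, with $\Omega=i\,dt\wedge dw/w$.

For $\tilde A_{2k-1}$, take $q=t^{2k}$ and $\theta(t,w)=(\bar t,-1/\bar w)$.
This involution extends over $t=0$. It acts on the components of the central
fibre, indexed by $\Z/2k$, by $j\mapsto-j$. A fixed point with $t\neq0$ would
have $t$ real and $|w|^2=-q^m$ for some integer $m$, which is impossible. The
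map $(\re t,(\im t)^2)$ descends to the quotient and has the required zero
fibre.

For $\tilde D_{2k}$, take $q=p^2$ with $p=t^{2k-4}/2$, and put
\[
  \iota(t,w)=(-t,1/w),\qquad\theta(t,w)=(\bar t,-\bar p/\bar w).
\]
These involutions commute. The first preserves $\Omega$ and has four fixed
points, over $t=0$. The minimal resolution $X$ of the quotient by $\iota$ has a
central fibre of type $I^*_{2k-4}$, that is $\tilde D_{2k}$, and $\theta$ acts
on $X$.

For $t\neq0$, a fixed point of $\theta$ would have $t$ real and
$|w|^2=-pq^m<0$. A fixed point of $\theta\iota$ would give $|p|=|q|^m$, which
is impossible since $0<|q|=|p|^2<1$. So $\theta$ is free on $X$, and
$(\re t^2,(\im t^2)^2)$ is the required momentum map on $X/\theta$.

\paragraph{Dynkin diagrams.}
Let $\mathcal G\subset SU(2)$ be a non-trivial finite group and $X$ the minimal
resolution of $\C^2/\mathcal G$. The form $du\wedge dv$ induces a holomorphic
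symplectic form on $X$. The exceptional set $E$ is a configuration of spheres
along a Dynkin diagram, and every diagram $A_k$, $D_k$, $E_6$, $E_7$, $E_8$
arises in this way.

For $\omega=\re(du\wedge dv)$, the function $h=|u|^2+|v|^2$ generates a circle
action on $\C^2$ which commutes with $\mathcal G$. Real invariant polynomials
separate the orbits of a compact group. So there is a real polynomial $g$,
invariant under the circle and under $\mathcal G$, with
$dh\wedge dg\not\equiv0$. For any integer $\nu\geq1$,
\[
  F=(h^\nu,h^\nu g)
\]
is a polynomial momentum map on $\C^2$. It induces a continuous subanalytic map
on $X$, analytic off $E$, whose zero fibre is $E$.

By the \L ojasiewicz inequality, the derivatives of $h$ and $g$ of order at most
$2$ on $X\setminus E$ are bounded near $E$ by a fixed negative power of $h$. For
$\nu$ large, $F$ is therefore $C^2$ on $X$, with vanishing $2$-jet on $E$. Its
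joint flow is the identity on $E$, and elsewhere is induced by an analytic flow
on $\C^2$. Its graph is thus subanalytic, and $F$ is tame.

\paragraph{Their quotients.}
For $A_{2k-1}$, the group $\mathcal G$ is cyclic of order $2k$, and
$\C^2/\mathcal G$ is the surface $xy=z^{2k}$, where $x=u^{2k}$, $y=v^{2k}$ and
$z=uv$. Choose $\zeta$ with $\zeta^{2k}=-(-1)^k$ and put
\[
  \theta(u,v)=(\zeta\bar v,-\zeta^{-1}\bar u).
\]
This map preserves $h$ and $\omega$, commutes with $\mathcal G$, and has its
square in $\mathcal G$. It induces an antiholomorphic involution of $X$ which
reverses the chain $E$.

At a fixed point in $\C^2/\mathcal G$, the coordinate $z$ is imaginary and
$x=\zeta^{2k}\bar y$. The equation $xy=z^{2k}$ becomes $-|y|^2=|z|^{2k}$, so the
point is the origin. Hence $\theta$ is free on $X$. Choosing $g$ invariant under
$\theta$ as well, we get a tame momentum map on $X/\theta$ with zero fibre
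$E/\theta$. This completes the proof of Theorem~\ref{theo:main}.\qed

\section{Further remarks}

\paragraph{Isolated singular leaves.}
Let $n=2$, and let $\Lambda$ be a nodal leaf of a tame momentum map, with
orientable components. Suppose that $F$ has no critical point near $\Lambda$
outside $\Lambda$. Then \emph{$\Lambda$ is a torus or a configuration of spheres
along an extended Dynkin diagram}. Thus one recovers exactly the nodal members
of Kodaira's list.

Indeed, with $N_\Lambda$ as in \eqref{equ:N} and $\delta$ small,
$N_\Lambda\setminus\Lambda$ fibres over a punctured disc. The fundamental group
$\Z^2$ of a nearby leaf therefore injects into that of
$N_\Lambda\setminus\Lambda$. If the graph were a Dynkin diagram, $\Lambda$ would
have arbitrarily small neighbourhoods $U$ with $U\setminus\Lambda$ homotopy
equivalent to $S^3/\mathcal G$. The injection would then factor through a
finite group.

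\paragraph{Three degrees of freedom.}
A closed connected $3$-manifold is a Lagrangian leaf of an analytic momentum map
if and only if its fundamental group has an abelian subgroup of finite index.
Necessity is part of Theorem~\ref{theo:graph}. Conversely, by geometrisation
such a manifold is a quotient of $\R^3$, of $S^3$, or of $S^2\times\R$, in the
last case by a subgroup of $\{\pm1\}\times\mathrm{Isom}(\R)$. The zero section
of its cotangent bundle is then the zero fibre of the following maps.
\begin{itemize}
\item For $\R^3$, take three independent homogeneous polynomials in the momenta,
  invariant under the holonomy, one of which is $|\xi|^2$.
\item For $S^3$, let $\mu_\pm\in\R^3$ be the left and right momenta, and take
  $(|\mu_+|^2,g_+(\mu_+),g_-(\mu_-))$, where $g_\pm$ are homogeneous invariant
  polynomials independent of the norm.
\item For $S^2\times\R$, take $(|\mu|^2,\mu_3,\xi^2)$, where $\mu$ is the
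  angular momentum and $\xi$ the momentum along $\R$.
\end{itemize}

\paragraph{The role of tameness.}
Some hypothesis of this kind is needed, because any compact connected Lagrangian
with transverse double points is a leaf of a $C^\infty$ momentum map. This
follows from a construction of Fomenko \cite{fomenko}. On the plumbing, let $f$
be a smooth function of $r$, sufficiently flat at $0$, positive for $r>0$ and
locally constant on a dense open set. Pack the regions where $f$ is constant
with disjoint Darboux balls whose union is dense. Then add to $(f,0,\dots,0)$,
in each ball, a sufficiently small toric system which is flat along the
boundary.

\paragraph{What remains open.}
Our models for the extended diagrams and their quotients are analytic. Those for
the Dynkin diagrams are tame, and of class $C^k$ for any prescribed $k$, but
they are not claimed to be analytic. In particular we do not know whether $E_8$
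is a leaf of an analytic system. For $n\geq3$ we have not determined which ADE
graphs and which components occur. Finally, Theorem~\ref{theo:cotangent}
concerns open manifolds and compact leaves. It does not decide whether every
closed symplectic manifold carries an analytic integrable system.

\end{document}
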